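\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\lie}{\mathcal{L}}
\newcommand{\Go}{\mathring G}
\newcommand{\go}{\mathring g}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Ricci flow and the Einstein flow]{Ricci flow and large-data attractors for the Einstein flow}
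\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in high dimension, the Ricci flow decides the fate of a class of large solutions of the vacuum Einstein equations. To an arbitrary metric $g_0$ on a manifold $X$ we attach explicit vacuum data on $X\times B$, where $B$ is a closed hyperbolic manifold of dimension $N$. As $N\to\infty$, the developments converge to the Ricci flow of $g_0$. If this Ricci flow converges to a stable negative Einstein metric, compact or not, then for every large fixed $N$ the spacetime is future geodesically complete and is attracted to a Lorentz cone. If the Ricci flow shrinks to a round point, the spacetime recollapses. Both conclusions hold on open sets of data without symmetry, and $g_0$ is not assumed to be close to an Einstein metric. They apply, for example, to every metric on a closed orientable surface other than the torus, and to every K\"ahler metric on a canonically polarized manifold with unobstructed deformations. The proof uses a gauge in which the vacuum equations are a damped wave version of the Ricci--DeTurck flow, with friction equal to the square root of the dimension minus one.
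\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $(M,\ga)$ be a complete Einstein manifold of dimension $d$ with $\Ric(\ga)=-\ga$, and put $\mu=\sqrt{d-1}$. The \emph{Lorentz cone}
\[
e^{2t/\mu}(-dt^2+\ga)=-d\rho^2+\rho^2\frac{\ga}{d-1},\qquad \rho=\mu e^{t/\mu},
\]
solves the vacuum Einstein equations. For closed $M$, Andersson and Moncrief \cite{AM04,AM11} proved that these cones attract all nearby solutions when $\ga$ is linearly stable and has a smooth moduli space. Wang and Yuan \cite{WY} treated the open Milne model. Wang \cite{Wang} treated non-compact backgrounds of dimension $d\ge4$ under a sign condition on the Weyl tensor.

Behind these theorems lies a larger expectation, formulated by Fischer and Moncrief \cite{FM} and by Anderson \cite{And}. The expanding Einstein flow should find the canonical geometry of the underlying manifold from general initial data, as the Ricci flow does. Its counterpart for positive curvature is the closed universe recollapse conjecture \cite{BGT}. Beyond perturbation theory little has been proved. The results of \cite{And,Rei,Lott} assume a curvature bound along the whole evolution, and those of \cite{LW,AH} concern solutions governed by ordinary differential equations. The maximum principles that control large Ricci flows have no analogue for a hyperbolic system.

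In this paper we turn the analogy between the two flows into a theorem, at the price of adding dimensions. We then use it to transfer global results for the Ricci flow to the vacuum equations.

\subsection{Main result}
Let $X$ be a connected manifold of dimension $n\ge2$. We write the Ricci flow in the normalized form
\begin{equation}\label{RF}
\p_\tau g=-2(\Ric(g)+g),\qquad g(0)=g_0,\qquad 0\le\tau<\tau_* .
\end{equation}
Thus $e^{2\tau}g(\tau)$ is the usual Ricci flow at time $(e^{2\tau}-1)/2$. We call the solution \emph{regular} if, on compact time intervals, the metrics have uniformly bounded geometry and $\Ric(g)+g$ is bounded in every Sobolev space. Bounded geometry means completeness, a positive injectivity radius, and bounds for all covariant derivatives of the curvature. Regularity is automatic when $X$ is closed.

Let $(B,\ga_B)$ be any closed connected hyperbolic manifold of dimension $N\ge3$, scaled so that $\Ric(\ga_B)=-\ga_B$. Set
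\[
M=X\times B,\qquad d=n+N,\qquad \mu=\sqrt{d-1}.
\]
Let $R_0$ be the scalar curvature of $g_0$. For large $N$ we define the data $\D_N(g_0)=(\tilde g,K)$ on $M$ by
\begin{equation}\label{data}
\begin{gathered}
\tilde g=g_0+\ga_B,\qquad K=\frac1\mu\Big((1+\chi)g_0+\big(1-\tfrac{n-1}{N}\chi\big)\ga_B\Big),\\
\chi=\frac{N}{n-1}\Big(1-\sqrt{1+\tfrac{n-1}{N}(R_0+n)}\Big).
\end{gathered}
\end{equation}
Our sign convention makes $K$ positive on expanding slices. These data solve the vacuum constraints for every $g_0$ (Appendix \ref{app-constraint}). They are the data of a Lorentz cone when $\Ric(g_0)=-g_0$.

For a tensor $u$ on $\R\times X$ we use the norm
\[
\|u\|_k=\|u\|_{H^{k+1}}+\|\p_tu\|_{H^k}
\]
on each time slice; see Section \ref{sec-notation}.

\begin{theorem}[Ricci flow limit]\label{thm-limit}
Let $g(\tau)$ be a regular solution of \eqref{RF}. For every $T<\tau_*$ and every $k$ there are constants $N_0$ and $C$ with the following property. If $N\ge N_0$, the vacuum development of $\D_N(g_0)$ contains a region $[0,\mu T]\times X\times B$ on which the metric is
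\[
\breve g=e^{2t/\mu}(G+\ga_B),
\]
where $G$ is a Lorentz metric on $[0,\mu T]\times X$ and
\[
\sup_{0\le t\le\mu T}\big\|G-\big(-dt^2+g(t/\mu)\big)\big\|_k\le CN^{-1/2}.
\]
\end{theorem}

The next two theorems describe the whole future for a fixed $N$. For an Einstein metric $\ga$ let
\[
(Lh)_{ij}=(\n^*\n h)_{ij}-2R_{ipjq}h^{pq}
\]
be the Einstein operator on symmetric $2$-tensors.

\begin{definition}\label{def-stable}
A metric $\ga$ of bounded geometry with $\Ric(\ga)=-\ga$ is \emph{stable} if one of the following holds.
\begin{itemize}
\item[(S1)] $L\ge c>0$ on $L^2$.
\item[(S2)] The manifold is closed, $L\ge0$, and there is a smooth family of metrics $\ga_p=\ga+p+O(|p|^2)$, defined for small $p\in\ker L$, such that $\Ric(\ga_p)=-\ga_p$ and the identity map from $\ga_p$ to $\ga$ is harmonic.
\end{itemize}
\end{definition}

Condition (S2) is the hypothesis of \cite{AM11}. Below, a neighbourhood of $\D_N(g_0)$ is taken in $H^{m+1}\times H^m$ for a large $m=m(N)$. It consists of vacuum data on $M$ that differ from $\D_N(g_0)$ by tensors lying in all Sobolev spaces. No symmetry or product structure is imposed on them.

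\begin{theorem}[Large-data attractors]\label{thm-attr}
Let $g(\tau)$ be a regular solution of \eqref{RF} with $\tau_*=\infty$. Suppose that there are times $\tau_j$, diffeomorphisms $\varphi_j$ and a stable Einstein metric $\ga$ such that $\varphi_j^*g(\tau_j)-\ga\to0$ in every Sobolev norm.

Then there is $N_0$ such that, for each $N\ge N_0$, all data in a neighbourhood of $\D_N(g_0)$ have future causally geodesically complete developments. After some time the metric has the form $e^{2t/\mu}G$ on $[t_1,\infty)\times M$, with
\[
\big\|G-(-dt^2+\ga_\infty+\ga_B)\big\|_m\le Ce^{-ct/\mu}.
\]
Here $c>0$, and $\ga_\infty$ is an Einstein metric on $X$ close to $\ga$. In case \textup{(S1)}, $\ga_\infty=\ga$.
\end{theorem}

\begin{theorem}[Large-data recollapse]\label{thm-rec}
Let $X$ be closed, and suppose that the Ricci flow of $g_0$ shrinks to a round point. That is, $\ell_j^{-2}\varphi_j^*g(\tau_j)$ converges smoothly to a metric of constant positive curvature, for some times $\tau_j$, numbers $\ell_j\to0$ and diffeomorphisms $\varphi_j$.

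Then there is $N_0$ such that, for each $N\ge N_0$, all data in a neighbourhood of $\D_N(g_0)$ recollapse. The maximal development contains an expanding, a maximal and a contracting Cauchy hypersurface, and the lengths of its timelike curves are uniformly bounded.
\end{theorem}

\begin{corollary}\label{cor}
Theorem \ref{thm-attr} applies to
\begin{enumerate}
\item every metric on a closed orientable surface of genus at least two;
\item every K\"ahler metric on a compact complex manifold with ample canonical bundle and unobstructed deformations;
\item every metric on a closed hyperbolic $3$-manifold whose Ricci flow exists for all time.
\end{enumerate}
Theorem \ref{thm-rec} applies to every metric on $S^2$, to every closed $3$-manifold of positive Ricci curvature, and to every closed manifold of dimension at least four with strictly $\frac14$-pinched positive curvature.
\end{corollary}

\begin{proof}
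The Ricci flow converges in case (1) by \cite{Ham88}, in case (2) by \cite{Cao,Tsuji,TZ}, and in case (3) by \cite{Per2,KL}. The limits are stable by Teichm\"uller theory and by \cite{Koi78,Koi83,DWW}; see also \cite[\S2]{AM11}. The last assertion follows from \cite{Ham88,Chow,Ham82,BS}.
\end{proof}

\begin{remark}
The data are large. The metric $g_0$ can be arbitrarily far from every Einstein metric. Measured in units of the expansion rate $\tr K/d$, the curvature of the factor $X$ is about $N$ times that of $g_0$.
\end{remark}

\begin{remark}
Hyperbolic metrics of positive injectivity radius satisfy (S1) in dimension at least three. They are exactly the backgrounds allowed in \cite{Wang}: the quadratic form that is required there to be non-positive has zero trace, so the Weyl tensor must vanish. On $\mathbb H^n$, $n\ge4$, the Ricci flow is known to converge from compactly supported perturbations that are small only in $C^0$, with a bound in $L^2$ \cite{SSS}. Such metrics may have arbitrarily large curvature.
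\end{remark}

\begin{remark}
The number $N_0$ depends on $g_0$, through bounds for its Ricci flow. Our theorems therefore do not settle the conjectures above in any fixed dimension, in particular not in dimension $1+3$. Ricci flows that collapse, need surgery or converge to Ricci-flat metrics are covered only by Theorem \ref{thm-limit}.
\end{remark}

\subsection{Related works}
The idea of thickening a Ricci flow by a factor of large dimension is due to Perelman \cite[\S6]{Per1}. Using a sphere, he obtained metrics that are Ricci-flat up to an error $O(N^{-1})$. Related space-time constructions have been used to study Harnack inequalities \cite{CT}. In physics, Schmidhuber and Tseytlin \cite{ST} observed that strong cosmological friction reduces the string equations to the renormalization group flow. Ricci flows also appear in the large dimension expansion of Emparan and Suzuki \cite{ES}. These constructions are approximate or formal. We are not aware of an earlier theorem deriving the Ricci flow from exact solutions of the vacuum Cauchy problem, or transferring its long time behaviour to them.

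When $g_0$ is homothetic to an Einstein metric, our product spacetimes are doubly warped products of the kind studied in \cite{AH}. Mondal \cite{Mon} proved a large data theorem for vacuum equations with a positive cosmological constant. In that setting the expansion is accelerated and no Ricci flow is involved.

Our gauge combines DeTurck's trick \cite{DeT} with gauge source functions and constraint damping, as used in \cite{Rin08,GCHM}. Proposition \ref{prop-stat} below is a stability statement for a Lorentz cone, known for closed manifolds from \cite{AM11}. What we need from it is that its constants do not depend on the friction.

\subsection{Comments on the proof}

\subsubsection{The Einstein flow as a damped Ricci flow}
Write the spacetime metric as $e^{2t/\mu}G$. In a suitable wave gauge the vacuum equations become exactly
\[
2\Ric(G)-\lie_VG+\mu\,\p_tG+2(G+dt^2)=0,
\]
where $V$ is the DeTurck vector field. The dimension enters only through the friction $\mu=\sqrt{d-1}$. An Einstein factor is a stationary solution of this equation, so multiplying by $B$ increases $\mu$ and changes nothing else. In the slow time $\tau=t/\mu$ the second time derivative has coefficient $\mu^{-2}$, and the limit equation is \eqref{RF}. In particular we can do the analysis on $X$, with Sobolev constants that do not depend on $N$.

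\subsubsection{From bounded times to all times}
The error $N^{-1/2}$ in Theorem \ref{thm-limit} does not tend to zero at fixed $N$. The basin of the cone over $X\times B$ given by a small data theorem depends on $N$ in an uncontrolled way. We bridge this gap by comparing the solution with exact solutions, so that every error is proportional to the distance from them.

\subsubsection{Recollapse}
As $X$ shrinks to size $\ell$, the effective friction $\mu\ell$ decreases, and the Ricci flow approximation fails when $\ell\sim\mu^{-1}$. About $\log N$ halvings of the scale take place before that time. We show that the deviation from a homogeneous solution contracts at each stage. The last stage is then governed by an ordinary differential equation, along which the mean curvature changes sign.

\subsection{Outline of the paper}
Section \ref{sec-pre} fixes notation. Section \ref{sec-eq} derives the main equations. Section \ref{sec-energy} contains the energy estimates and the proof of Theorem \ref{thm-limit}. Section \ref{sec-long} proves Theorems \ref{thm-attr} and \ref{thm-rec}. The appendices collect the local theory and some identities.

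\section{Preliminary}\label{sec-pre}

\subsection{Geometric notations and Sobolev norms}\label{sec-notation}
Greek indices run over $0,\dots,n$ and Latin indices over $1,\dots,n$. A \emph{reference} is a family of metrics $\go(\tau)$ on $X$, $0\le\tau\le T$, of uniformly bounded geometry, whose $\tau$-derivatives are bounded together with all their covariant derivatives. Given $\mu\ge1$, we put
\[
t=\mu\tau,\qquad \Go=-dt^2+\go(t/\mu).
\]
We denote by $\n$ the torsion-free connection on $\R\times X$ whose only nonzero Christoffel symbols are those of $\go(t/\mu)$. In particular $\n_0=\p_t$.

The norms $H^k$ and $C^k$ are taken on a time slice. They involve only spatial derivatives and are measured with $dt^2+\go$. The norm $L^2_\tau$ refers to the measure $d\tau$ on $[0,T]$. We fix an integer $k>\frac n2+1$. Then $H^k\subset C^1$, and the usual product, commutator, Moser and interpolation inequalities hold with constants that depend only on the bounds for the reference.

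Everything said about a general manifold $X$ also applies to $M$, with $k$ replaced by an integer $m>\frac d2+1$.

\subsection{Stable Einstein spaces}
For a hyperbolic metric of dimension $N\ge3$ with $\Ric=-\ga$, Koiso's Bochner formula \cite{Koi78} gives $L\ge\frac{N-2}{N-1}$ on trace-free tensors. On pure trace tensors $L=\n^*\n+2$. So such a metric satisfies (S1) if its injectivity radius is positive.

\begin{lemma}\label{lem-stable}
If $\ga$ is stable, then so is $\ga+\ga_B$, with the same kernel and, in case \textup{(S2)}, the family $\ga_p+\ga_B$. In case \textup{(S2)}, $\ga_p$ is stable for all small $p$.
\end{lemma}

\begin{proof}
The Einstein operator of the product preserves the splitting into $XX$, $XB$ and $BB$ components. On the first it is $L_X+(\n^*\n)_B$, and on the last it is $L_B+(\n^*\n)_X$. On the mixed components it is $\n^*\n$. This is at least $1$, because the Hodge Laplacian $\n^*\n-1$ on $1$-forms of $B$ is non-negative. The first claim follows.

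For the second claim fix a small $p_0$. The Jacobi operator $\n^*\n+1$ of the identity map is invertible. By the implicit function theorem we can pull back the metrics $\ga_p$, for $p$ near $p_0$, so that the identity map to $\ga_{p_0}$ is harmonic. The tangent vectors of the new family lie in the kernel of the Einstein operator of $\ga_{p_0}$, and they are linearly independent by continuity. By continuity of the spectrum, this operator has exactly $\dim\ker L$ eigenvalues near zero and all others are positive. Hence (S2) holds at $\ga_{p_0}$.
\end{proof}

\section{The main equations}\label{sec-eq}

\subsection{A damped wave system}
For a Lorentz metric $G$ and parameters $\mu\ge1$, $0\le\la\le1$, define
\begin{align}
V^\sigma&=G^{\alpha\beta}\big(\Gamma[G]-\Gamma[\n]\big)^\sigma_{\alpha\beta},\qquad
Z=V-\mu\,\mathrm{grad}_G\,t-\mu\,\p_t,\label{def-Z}\\
P(G)&=2\Ric(G)-\lie_VG+\mu\,\p_tG+2\la(G+dt^2).\label{def-P}
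\end{align}
We take $\la=1$ unless stated otherwise. DeTurck's identity gives
\begin{equation}\label{P-wave}
P(G)=\square_GG+Q(G,\n G),\qquad \square_Gw:=-G^{\alpha\beta}\n_\alpha\n_\beta w+\mu\,\p_tw,
\end{equation}
where
\[
Q=G^{-1}*G^{-1}*\n G*\n G+G^{-1}*G*\mathrm{Rm}[\n]+2\la(G+dt^2)
\]
and $*$ denotes contractions with constant coefficients. Note that $\mu$ multiplies only the friction term.

\begin{lemma}\label{lem-gauge}
Let the spatial manifold have dimension $d=\mu^2+1$, and let $G$ solve $P(G)=0$. Suppose that on one slice $Z=0$ and the data induced by $\breve g=e^{2t/\mu}G$ satisfy the vacuum constraints. Then $Z\equiv0$ and $\Ric(\breve g)=0$.

Moreover, given $G$ and $\p_tG_{ij}$ on a slice, the condition $Z=0$ determines $\p_tG_{0\sigma}$ uniquely.
\end{lemma}

\begin{proof}
By Appendix \ref{app-conf},
\begin{equation}\label{conf}
2\Ric(\breve g)=P(G)+e^{-2t/\mu}\lie_Z\breve g .
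\end{equation}
Let $P(G)=0$, put $Z_\alpha=G_{\alpha\beta}Z^\beta$, and let $\breve D$ be the Levi-Civita connection of $\breve g$. Then
\[
2\Ric(\breve g)_{\alpha\beta}=\breve D_\alpha Z_\beta+\breve D_\beta Z_\alpha+\tfrac2\mu\big(\p_\alpha t\,Z_\beta+\p_\beta t\,Z_\alpha\big).
\]
The contracted Bianchi identity is therefore a linear homogeneous wave equation for $Z$. Where $Z=0$ on a slice, the constraints force its normal derivative to vanish. Hence $Z\equiv0$.

Finally, the components $\p_tG_{0\sigma}$ enter $V_0$ only through $\frac12G^{00}\p_tG_{00}$, and $V_i$ only through $G^{00}\p_tG_{0i}$. This proves the last claim.
\end{proof}

\subsection{Products, changes of gauge and scaling}\label{sec-ops}
We use three operations, together with pull-back by diffeomorphisms of $X$.

\emph{Products.} Since $\Ric(\ga_B)=-\ga_B$, we have, for the product connection,
\[
P(G+\ga_B)=P(G),\qquad Z(G+\ga_B)=Z(G).
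\]
So it suffices to solve $P(G)=0$ on $\R\times X$ with $\mu^2=n+N-1$, and to apply Lemma \ref{lem-gauge} on $\R\times M$.

\emph{Changes of gauge.} On any slice we may replace $\n$ by the connection $\n'$ of another reference. We keep $G$ and $\p_tG_{ij}$, so that the induced vacuum data do not change, and we adjust $\p_tG_{0\sigma}$ to restore $Z=0$. The adjustment is linear in the vector field
\begin{equation}\label{adjust}
G^{ij}\big(\Gamma[\n]-\Gamma[\n']\big)^l_{ij},
\end{equation}
with coefficients that are smooth functions of $G$. Solving again from this slice gives a further piece of the same maximal development.

\emph{Scaling.} Let $G$ solve $P=0$ and $Z=0$ with parameters $(\mu,\la)$, and let $\ell>0$ be a constant. Then $\ell^{-2}G$, written in the time $t/\ell$, solves the same equations with parameters $(\ell\mu,\ell^2\la)$. In these variables the vacuum metric is a constant multiple of $e^{2\la t/\mu}(G+\la^{-1}\ga_B)$, and $\mu^2/\la=d-1$. The mean curvature of its slices is a positive multiple of
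\begin{equation}\label{meancurv}
\tr K_G+(\mu+\la/\mu)\,\nu(t),
\end{equation}
where $\nu$ and $K_G$ are the future unit normal and the second fundamental form for $G$.

\subsection{The equation for a difference}
Let $\Q$ be the derivative of $Q(\cdot,0)$ at $\Go$, computed with the curvature of $\go(\tau)$ at frozen time. The linearization of $P$ at frozen time is $\p_t^2+\mu\p_t+\A$, where
\[
\A=\n^*\n+\Q=\Delta_L+2\la .
\]
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\go(\tau)$, with leading term $\n^*\n$. It acts separately on the function $u_{00}$, the $1$-form $u_{0i}$ and the tensor $u_{ij}$.

Let $P(G)=0$, let $G_*$ be a smooth comparison metric, and put $u=G-G_*$. By \eqref{P-wave},
\[
\square_Gu=-P(G_*)+(G^{\alpha\beta}-G_*^{\alpha\beta})\n_\alpha\n_\beta G_*-Q(G,\n G)+Q(G_*,\n G_*).
\]
Suppose that $\|G-\Go\|_k$ and $\|G_*-\Go\|_k$ are at most a small number $\de$. Since the part of $Q$ involving $\n G$ is quadratic, the product estimates give
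\begin{equation}\label{diff}
\|\square_Gu+\Q u\|_{H^k}\le C(\de+e)\|u\|_k+\|P(G_*)\|_{H^k},
\end{equation}
where
\[
e(t)=\sum_{\alpha,\beta}\|\n_\alpha\n_\beta G_*\|_{C^k}+\|\p_t\Go\|_{C^{k+1}} .
\]

\section{Energy estimates}\label{sec-energy}

Unless stated otherwise, the constants in this section do not depend on $\mu\ge1$ or on $\la\in[0,1]$.

\subsection{The linear estimate}
Set
\[
\m=\mu\|\p_tG\|_{C^0}+\mu\|\p_t\Go\|_{C^{k+1}} .
\]

\begin{lemma}\label{lem-energy}
There are constants $\de_0,c,C>0$, depending only on $k$ and on the bounds for the reference, with the following property. Suppose that $\|G-\Go\|_k\le\de\le\de_0$, and let $0\le\Lambda\le c\mu$. Then for every tensor $w$ there is an energy $E$ with $C^{-1}\|w\|_k^2\le E\le C\|w\|_k^2$ and
\begin{equation}\label{energy}
\begin{aligned}
\p_\tau E&+c\mu^2\|\p_tw\|^2_{H^k}+c\Lambda E\\
&\le C(\m+\de^2)E+C\|\square_Gw\|^2_{H^k}+C(1+\Lambda^2)\|w\|^2_{H^k}.
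\end{aligned}
\end{equation}
If the reference is static and $w=G-\Go$, the same holds with $k$ replaced by any $m>k$, while $\de$ still bounds only $\|w\|_k$. In this case the constants depend also on $m$ and $\mu$.
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product of $H^k$, and $\dot w=\p_tw$. Dividing by $-G^{00}$, we obtain
\[
\p_t^2w+\mu a\dot w=2b^i\n_i\dot w+h^{ij}\n_i\n_jw+F .
\]
Here $a-1$, $b$ and $h-\go^{-1}$ are $O(\de)$ in $H^{k+1}$, and $\|F\|\le C(\|\square_Gw\|+\|w\|)$. Put
\[
E_0=\|\dot w\|^2+\|w\|^2+\sum_{l\le k}\int_Xh^{ij}\,\n_i\n^lw\cdot\n_j\n^lw .
\]

Apply $\n^l$ to the equation, $l\le k$. Commuting $\n^l$ with $a$, $b$ and $h$ produces terms bounded in $L^2$ by $C\de(\mu\|\dot w\|+\|w\|_k)$. Commuting it with $\n_i$ and $\n_i\n_j$ produces terms bounded by $C(\|w\|+\de\|\dot w\|)$. Time derivatives that fall on $h$, on the connection or on the norms contribute at most $C\mu^{-1}\m E_0$. We pair first with $\n^l\dot w$, then with $\n^lw$, and integrate by parts. For small $\de_0$ this gives
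\begin{align*}
\p_tE_0&\le-\mu\|\dot w\|^2+C\|\dot w\|\big(\de\|w\|_k+\|w\|+\|F\|\big)+C\mu^{-1}\m E_0,\\
\p_t\langle w,\dot w\rangle&\le C\|\dot w\|^2-\tfrac14\|w\|^2_{H^{k+1}}+C\|w\|\big(\mu\|\dot w\|+\|w\|+\|F\|\big)+C\mu^{-1}\m E_0 .
\end{align*}

Let $E=E_0+\Lambda\mu^{-1}\langle w,\dot w\rangle$, which is equivalent to $E_0$ if $c$ is small. Recall that $\p_\tau=\mu\p_t$. The term $C\Lambda\|\dot w\|^2$ is absorbed by $\mu^2\|\dot w\|^2$. For the other terms we use
\begin{align*}
C\mu\|\dot w\|\big(\de\|w\|_k+(1+\Lambda)\|w\|+\|F\|\big)&\le\tfrac14\mu^2\|\dot w\|^2\\
&\quad+C'\big(\de^2E+(1+\Lambda^2)\|w\|^2+\|F\|^2\big)
\end{align*}
and $2\Lambda\|w\|\|F\|\le\Lambda^2\|w\|^2+\|F\|^2$. This proves \eqref{energy}.

For the last assertion we use Moser's inequality in the commutators. The only new terms are those with most derivatives on $a$, $b$ or $h$. They are bounded by
\[
C\|w\|_{H^m}\big(\mu\|\dot w\|_{C^1}+\|w\|_{C^2}\big)\le C\mu\de\|w\|_{H^m},
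\]
so they are included in the last term of \eqref{energy}.
\end{proof}

\subsection{The bootstrap argument}

\begin{proposition}\label{prop-exist}
Let $G_*$ be a smooth comparison metric on $[0,\mu T]\times X$ with
\[
\int_0^T\big(e^2+\mu\|\p_tG_*\|_{C^0}\big)\,d\tau\le A .
\]
Given Cauchy data for $G$, put $u=G-G_*$ and
\[
r=\|u(0)\|_k+\|P(G_*)\|_{L^2_\tau H^k},\qquad \de=r+\sup_t\|G_*-\Go\|_k .
\]
There are $\de_1$ and $C$, depending only on $k$, $T$, $A$ and the reference, such that the following holds if $\de\le\de_1$. The solution of $P(G)=0$ exists on $[0,\mu T]$, and
\begin{equation}\label{apriori}
\sup_t\|u\|_k+\mu\|\p_tu\|_{L^2_\tau H^k}\le Cr .
\end{equation}
If in addition $P(G_*)=0$, then $f:=\p_t^2u+\mu\p_tu+\A u$ satisfies
\begin{equation}\label{remainder}
\|f\|_{L^2_\tau L^2}\le C\big(\de+\|e\|_{L^2_\tau}\big)\,r .
\end{equation}
\end{proposition}

\begin{proof}
We make the bootstrap assumptions
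\[
\|u\|_k\le\de_0/2,\qquad \mu\|\p_tu\|_{L^2_\tau H^k}\le1 .
\]
The second one gives $\int\m\,d\tau\le C(A+\sqrt T+T)$. Apply Lemma \ref{lem-energy} to $u$ with $\Lambda=0$, and use \eqref{diff}:
\[
\p_\tau E+c\mu^2\|\p_tu\|^2_{H^k}\le C(1+\m+e^2)E+C\|P(G_*)\|^2_{H^k}.
\]
Gr\"onwall's inequality yields \eqref{apriori}. For small $\de_1$ this improves both assumptions, so the solution exists up to $t=\mu T$ by Appendix \ref{app-local}.

Now let $P(G_*)=0$. The equation, together with \eqref{diff} and \eqref{apriori}, gives $\|\p_t^2u\|_{L^2_\tau L^2}\le Cr$. Since
\[
f=\square_Gu+\Q u+(G^{\alpha\beta}-\Go^{\alpha\beta})\n_\alpha\n_\beta u ,
\]
the bound \eqref{remainder} follows from \eqref{diff}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-limit}}
We may assume $k>\frac n2+1$. Take the Ricci flow $g(\tau)$ as the reference, and $G_*=\Go$. For a static product $-dt^2+g$ we have $V=0$. Hence, by \eqref{RF}, the terms of $P(\Go)$ of order one cancel:
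\[
2\Ric(g)+\p_\tau g+2g=0 .
\]
Every remaining term contains a $t$-derivative of $g(t/\mu)$ with no factor $\mu$. By regularity of the flow, $\|P(\Go)\|_{H^k}+e\le C/\mu$.

At $t=0$ we prescribe
\[
G=-\alpha^2dt^2+g_0,\qquad \alpha^{-1}=1-\tfrac{n-1}{N}\chi,\qquad \p_tG_{ij}=\tfrac2\mu\big(\alpha(1+\chi)-1\big)g_{0ij}.
\]
The second fundamental form of the slice $t=0$ in $e^{2t/\mu}(G+\ga_B)$ is
\[
\frac1{2\alpha}\p_tG_{ij}+\frac1{\mu\alpha}(g_0+\ga_B)=K .
\]
So the induced data are $\D_N(g_0)$. We determine $\p_tG_{0\sigma}$ from $Z=0$, which reads $V=\mu(1-\alpha^{-2})\p_t$.

The function $\chi$ is bounded in every Sobolev norm, uniformly in $N$. Therefore $\alpha-1=O(\mu^{-2})$ in $H^{k+1}$ and $\p_tG=O(\mu^{-1})$ in $H^k$. It follows that $\|G-\Go\|_k\le C/\mu$ at $t=0$. Proposition \ref{prop-exist} applies for large $N$, with $r\le C/\mu$. By Lemma \ref{lem-gauge}, $e^{2t/\mu}(G+\ga_B)$ is a vacuum metric. \qed

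\section{Long time behaviour}\label{sec-long}

\subsection{Estimates near an Einstein metric}
Let $\ga$ be stable, and use it as a static reference. The metrics $G_p=-dt^2+\ga_p$ solve $P=0$ and $Z=0$. In case (S1) only $p=0$ occurs. The operator $\A$ equals $\n^*\n+2$ on $u_{00}$, $\n^*\n+1$ on $u_{0i}$, and $L$ on $u_{ij}$. Thus $\ker\A=\ker L$, and $\A\ge c_0>0$ on the orthogonal complement. Let $\Pi$ be the orthogonal projection onto the kernel.

\begin{proposition}\label{prop-stat}
There are $\de_2,c,C>0$, independent of $\mu\ge1$, with the following property. If $\|G-G_0\|_k\le\epsilon\le\de_2$ at $t=0$, then the solution of $P(G)=0$ exists for all $t\ge0$, and
\[
\|G-G_{p_\infty}\|_k\le C\epsilon\,e^{-c\tau}\qquad\text{for some }|p_\infty|\le C\epsilon .
\]
\end{proposition}

\begin{proof}
We find a time $T$ with the following property. If $\|G-G_p\|_k\le r$ at $\tau=0$, with $|p|+r$ small, then there is $p'$ such that
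\begin{equation}\label{step}
|p'-p|\le Cr,\qquad \sup_{\tau\le T}\|G-G_{p'}\|_k\le C_Tr,\qquad \|G-G_{p'}\|_k\big|_{\tau=T}\le r/2 .
\end{equation}
Iterating \eqref{step} proves the proposition. Constants without the subscript $T$ do not depend on $T$.

Let $p'=p+\Pi\big(G-G_p+\mu^{-1}\p_tG\big)\big|_{t=0}$ and $u=G-G_{p'}$. Write $\sigma=(|p|+r)r$. Since $\ga_{p'}-\ga_p=p'-p+O(\sigma)$, we have
\[
\|u(0)\|_k\le Cr,\qquad \Pi(u+\mu^{-1}\p_tu)(0)=O(\sigma).
\]
Proposition \ref{prop-exist} with $G_*=G_{p'}$ gives the second bound in \eqref{step}. It also gives $\int_0^T\m\,d\tau\le C_Tr\le1$ and $\|f\|_{L^2_\tau L^2}\le C_T\sigma$.

{\bf 1) The $L^2$ norm.} The component $y=\Pi u$ satisfies $\p_\tau(y+\mu^{-1}\p_ty)=\Pi f$. Hence $|y+\mu^{-1}\p_ty|\le C_T\sigma$, and integrating once more gives $|y|\le Ce^{-\mu^2\tau}r+C_T\sigma$.

For $z=u-y$ we use $L^2$ inner products and set
\[
E_1=\|\p_tz\|^2+\langle\A z,z\rangle+c_1\mu^{-1}\langle z,\p_tz\rangle .
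\]
Then
\begin{align*}
\p_\tau E_1={}&-(2\mu^2-c_1)\|\p_tz\|^2-c_1\mu\langle z,\p_tz\rangle-c_1\langle\A z,z\rangle\\
&+\langle f,2\mu\p_tz+c_1z\rangle .
\end{align*}
If $c_1$ is small compared with $c_0$, the right side is at most $-cE_1+C\|f\|^2$. Altogether,
\begin{equation}\label{low}
\|u(\tau)\|_{L^2}\le Ce^{-c\tau}r+C_T\sigma .
\end{equation}

{\bf 2) The top order.} Apply Lemma \ref{lem-energy} with a small fixed $\Lambda>0$. By \eqref{diff},
\[
\|\square_Gu\|_{H^k}\le C\|u\|_{H^k}+C_T(|p|+r)\|u\|_k .
\]
We interpolate $H^k$ between $L^2$ and $H^{k+1}$. For small $|p|+r$ this gives
\[
\p_\tau E+cE\le C\m E+C\|u\|_{L^2}^2 .
\]
With \eqref{low}, and a smaller $c$, we conclude that $\|u(T)\|_k\le Ce^{-cT}r+C_T\sigma$. Choose first $T$ large and then $|p|+r$ small. This proves \eqref{step}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-attr}}

{\bf 1) The product solution.} Choose $j$ so that $\varphi_j^*g(\tau_j)$ is very close to $\ga$ in $H^{k+1}$, and apply Theorem \ref{thm-limit} with $T=\tau_j$. On the last slice, pull back by $\varphi_j$ and change the gauge to that of $\ga$. By \eqref{adjust}, the new data satisfy
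\[
\|G-G_0\|_k\le C\|\varphi_j^*g(\tau_j)-\ga\|_{H^{k+1}}+C_jN^{-1/2}.
\]
Since $\de_2$ does not depend on $\mu$, Proposition \ref{prop-stat} applies for large $j$ and all $N\ge N_0(j)$. So the solution is global and converges in $\|\cdot\|_k$ to $-dt^2+\ga'$, where $\ga'=\ga_{p_\infty}$. By Lemma \ref{lem-stable}, $\ga'$ and $\ga'+\ga_B$ are stable. From now on $N$ is fixed.

{\bf 2) Higher derivatives.} Fix an integer $m>\max(k,\frac d2+1)$, and let $\epsilon>0$. At a late time change the gauge to that of $\ga'$. The vector field \eqref{adjust} vanishes when $G=-dt^2+\ga'$, so the adjustment is as small as we wish. By Proposition \ref{prop-stat} for $\ga'$, we may therefore assume that $u=G-(-dt^2+\ga')$ satisfies $\|u\|_k\le\epsilon$ at all later times.

Moser's inequality gives $\|\square_Gu\|_{H^m}\le C(\|u\|_{H^m}+\epsilon\|u\|_m)$, and we have $\m\le C\mu\epsilon$. Apply the last part of Lemma \ref{lem-energy} with a small fixed $\Lambda$, and interpolate. If $\epsilon$ is small in terms of $m$ and $\mu$, then
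\[
\p_\tau E+cE\le C\|u\|^2_{L^2}\le C\epsilon^2,\qquad E\sim\|u\|_m^2 .
\]
Hence $\|u\|_m\le C\epsilon$ after a further finite time.

{\bf 3) Data without symmetry.} Now apply Proposition \ref{prop-stat} on the manifold $M$, with the stable metric $\ga'+\ga_B$ and the exponent $m$. Let $\de_2'$ be its threshold. By step 2, the product solution comes within $\de_2'/2$ of $-dt^2+\ga'+\ga_B$ in finite time, after finitely many changes of gauge.

Given nearby vacuum data, we use the same initial lapse and shift, determine $\p_tG$ from $K$ and from $Z=0$, and make the same changes of gauge. By Cauchy stability the solution comes within $\de_2'$. Proposition \ref{prop-stat} and Lemmas \ref{lem-gauge} and \ref{lem-stable} give a global vacuum solution with the stated asymptotics.

{\bf 4) Completeness.} Let $x(s)$ be a future directed causal geodesic of $\breve g=e^{2t/\mu}G$ in the final region. Then $\mathcal E=-\breve g(x',\p_t)$ is comparable to $e^{2t/\mu}t'$, and $|x'|\le Ct'$. Moreover,
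\[
\mathcal E'=-\tfrac1\mu\breve g(x',x')-\tfrac12e^{2t/\mu}(\p_tG)(x',x')\le C+Ce^{-ct/\mu}\,t'\,\mathcal E .
\]
Gr\"onwall's inequality gives $\mathcal E\le C(1+s)$. Thus $t$ is bounded on bounded intervals of $s$. The slices are Cauchy hypersurfaces, so $t\to\infty$ along every inextendible causal geodesic. Hence these geodesics are future complete. \qed

\subsection{Estimates near a shrinking sphere}
Let $(X,\ga)$ be closed, of constant curvature, with $\Ric(\ga)=\ga$. We use the connection and the norms of $\ga$. A tensor is \emph{homogeneous} if it has the form $a(t)\,dt^2+b(t)\ga$.

A \emph{state} with parameters $(\mu,\la)$ is a set of Cauchy data $(G,\p_tG)$ obtained from the product vacuum solution by the operations of Section \ref{sec-ops}. Its evolution satisfies $P=0$ and $Z=0$. Given constants $\de$ and $D$, we call a state \emph{$r$-round} if there are homogeneous data $(G_*,\p_tG_*)$, with $G_*=-\alpha^2dt^2+\ga$, such that
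\begin{gather*}
|\alpha-1|+|\p_tG_*|\le\de,\\
\|G-G_*\|_{H^{k+1}}\le r,\qquad \|\p_tG-\p_tG_*\|_{H^k}\le Dr .
\end{gather*}

\begin{proposition}\label{prop-round}
There are $\theta\in(0,\frac14)$ and $D\ge1$ such that, for every sufficiently small $\de$, there are $r_0>0$ and $\mu_0\ge2/\theta$ with the following property. An $r$-round state with $r\le r_0$, $\mu\ge\mu_0$ and $\la\le\de$ evolves into an $(r/2)$-round state with parameters $(\ell\mu,\ell^2\la)$, where $\theta/2\le\ell\le2\theta$.
\end{proposition}

\begin{proof}
Take the reference $\go(\tau)=(1-2\tau)\ga$ on $[0,T]$, where $1-2T=\theta^2$. The constants are chosen in the order $\theta$, $D$, $\de$, and then $\mu_0$ and $r_0$. In particular we assume $\mu^{-1}+Dr\le\de$. The constants $C$ may depend on $\theta$, but not on $D$ or $\de$.

{\bf 1) The homogeneous solution.} We have $\|P(\Go)\|_{H^k}\le C(\la+\mu^{-1})\le C\de$. By Proposition \ref{prop-exist}, the solution $G_*$ of $P=0$ with the given homogeneous data exists on $[0,\mu T]$ and stays within $C\de$ of $\Go$. It is homogeneous, and it need not satisfy $Z=0$. Its two coefficients $y$ solve an equation
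\[
\ddot y+\mu\alpha^2\dot y=F(y,\dot y),
\]
where a dot is $\p_t$, the lapse $\alpha(t)$ is close to $1$, and $F$ is smooth and independent of $\mu$. From this equation and its time derivative,
\begin{equation}\label{hom}
|\dot y|\le C\de e^{-\mu t/2}+C\mu^{-1},\qquad |\ddot y|\le C(1+\mu\de)e^{-\mu t/4}+C\mu^{-2}.
\end{equation}
Hence $\|e\|_{L^2_\tau}\le C\de$ and $\int_0^T\mu|\p_tG_*|\,d\tau\le C$. We may now apply Proposition \ref{prop-exist} to $u=G-G_*$. It gives
\[
\sup_t\|u\|_k\le CDr,\qquad \|f\|_{L^2_\tau L^2}\le C\de Dr,\qquad \int_0^T\m\,d\tau\le C .
\]

{\bf 2) Comparison with the heat flow.} In this step $\Delta_L$ refers to $\ga$. Let $v$ solve
\[
\p_\tau v+(1-2\tau)^{-1}\Delta_Lv=0,\qquad v(0)=u(0),
\]
and put $w=u-v$. We claim that for any $\eta\in(0,1)$, if $\de$ is small enough in terms of $\eta$ and $D$, then
\begin{equation}\label{heat}
\|w\|_k\le\eta r\qquad\text{at }\tau=T .
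\end{equation}

The tensor $U=u+\mu^{-1}\p_tu$ satisfies
\[
\p_\tau U+(1-2\tau)^{-1}\Delta_LU=f-2\la u+\mu^{-1}(1-2\tau)^{-1}\Delta_L\p_tu .
\]
The right side is $O(\de Dr)$ in $L^2_\tau L^2$, and $U-u=O(\de Dr)$ in $L^2$ at all times. By Duhamel's formula, $\sup_\tau\|w\|_{L^2}\le C\de Dr$.

On $[T/2,T]$ the tensor $v$ is smooth, and each of its derivatives in $(\tau,x)$ is $O(r)$. Therefore $\|\square_Gv+\Q v\|_{H^k}\le C\de r$ there. With \eqref{diff} we get
\[
\|\square_Gw\|_{H^k}\le C\|w\|_{H^k}+C(\de+e)Dr .
\]
Apply Lemma \ref{lem-energy} to $w$ on $[T/2,T]$ with a large $\Lambda$, which is allowed once $\mu\ge\Lambda/c$. After interpolation we obtain
\[
\|w(T)\|_k\le\big(Ce^{-c\Lambda T}+C_\Lambda\de\big)Dr .
\]
Choosing first $\Lambda$ and then $\de$ proves \eqref{heat}.

{\bf 3) Recentering.} The heat flow multiplies an eigentensor of $\Delta_L$ with eigenvalue $\kappa$ by $\theta^\kappa$. Scaling with $\ell=\theta$ multiplies the components $00$, $0i$ and $ij$ by $1$, $\theta^{-1}$ and $\theta^{-2}$. By Appendix \ref{app-sphere} we can therefore write
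\[
v(T)=v_h+\psi\ga+v_s .
\]
Here $v_h$ is homogeneous, and $\psi$ is a first spherical harmonic, possibly zero. Both are $O(r)$. After scaling, the $H^{k+1}$ norm of $v_s$ is at most $C_0\theta^\beta r$, where $C_0$ and $\beta>0$ do not depend on $\theta$. We fix $\theta$ so that $C_0\theta^\beta\le\frac14$.

Let $\ell^2=\theta^2+O(\de)$ be the coefficient of $\ga$ in $G_*(T)+v_h$. Let $\varphi$ be the time-one flow of $\frac{n-1}{2\ell^2}\n\psi$. Then $\varphi^*(\ell^2\ga)=\ell^2\ga-\psi\ga+O(r^2)$ in every $C^j$, and so
\[
\varphi^*G(T)-\big(G_*(T)+v_h\big)=\varphi^*\big(v_s+w(T)\big)+O(r^2).
\]
The new state is obtained by pulling back by $\varphi$, returning to the gauge of $\ga$, and scaling by $\ell$. The new homogeneous data are the scaled versions of $G_*(T)+v_h$ and $\p_tG_*(T)$. We check the three conditions of roundness.

The deviation in position is at most $\frac14r(1+C\de)+C\eta r+Cr^2$. This is at most $r/2$ for small $\eta$ and $\de$.

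The deviation in velocity comes from $\p_tw$, from $\p_tv$, from pulling back $\p_tG_*$, and from the adjustment \eqref{adjust}. Each contribution is at most $Cr$, with $C$ independent of $D$. So the total is at most $Dr/2$ if $D$ was chosen large enough.

Finally, $|\p_tG_*(T)|\le C/\mu$ by \eqref{hom}. The condition $Z^0=0$ reads $G^{00}+1=V^0/\mu$, so the new lapse satisfies $|\alpha-1|\le C(\mu^{-1}+r)$. The sum of these two quantities, after scaling, is at most $\de$ if $\mu_0$ is large and $r_0$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm-rec}}
After multiplying the $\ell_j$ by a constant, the limit metric $\ga$ satisfies $\Ric(\ga)=\ga$. Choose $j$ large and apply Theorem \ref{thm-limit} with $T=\tau_j$. On the last slice, pull back by $\varphi_j$, scale by $\ell_j$ and pass to the gauge of $\ga$. For all large $N$ we obtain an $r_0$-round state with parameters $(\ell_j\sqrt{d-1},\ell_j^2)$, where $\ell_j^2\le\de$.

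Iterate Proposition \ref{prop-round} until the friction first drops below $\mu_0$. It then lies in $[\theta\mu_0/2,\mu_0)$. The number of steps tends to infinity with $N$. Hence the final state is $r_N$-round with $r_N\to0$, and its second parameter $\la=\mu^2/(d-1)$ tends to zero.

We claim that for all large $N$ the product solution has a slice of negative mean curvature. If not, take a sequence of exceptions with $N\to\infty$. Along a subsequence, the final states converge in $H^{k+1}\times H^k$ to homogeneous data, with parameters $(\mu,0)$. By Cauchy stability, the solutions converge on compact time intervals to the homogeneous solution $G$ with these data. It satisfies $P=0$ and $Z=0$. With $\phi=\mu t$, this means
\[
\Ric(G)=\mathrm{Hess}_G\,\phi,\qquad \mathrm{tr}_G\,\mathrm{Hess}_G\,\phi+|d\phi|_G^2=-\mu^2 .
\]
Write $G=-ds^2+b(s)^2\ga$, and let a prime denote $d/ds$. Put $q=b'/b$ and $\Theta=nq+\phi'$. The equations give
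\begin{equation}\label{ode}
q'+\Theta q=-b^{-2},\qquad \phi''+\Theta\phi'=\mu^2,\qquad \Theta'=-nq^2 .
\end{equation}
Initially $b=1$, $|q|\le C\de$ and $\phi'>0$. The function $\Theta$ is the limit of \eqref{meancurv}, so by our assumption $\Theta\ge0$ for as long as $G$ exists.

The third equation now gives $\Theta\le\Theta(0)$ and $n\int q^2\,ds\le\Theta(0)$. Thus $\log b$ is bounded on bounded intervals. By the first two equations, $q$, $\phi'$ and $1/\phi'$ are also bounded on bounded intervals. So the solution exists for all $s\ge0$.

As long as $q\ge0$ we have $q'\le-b^{-2}$. Since $\de$ is small, $q$ becomes negative before $b$ reaches $2$, and it then stays negative. From that time on,
\[
q'\le-\tfrac14+\Theta(0)|q| .
\]
Hence $|q|$ is eventually bounded below by a positive constant. This contradicts $\int q^2\,ds<\infty$, and the claim follows.

The initial slice has mean curvature $(d+\chi)/\mu>0$ for large $N$. By Cauchy stability, the development of any nearby data also contains a compact Cauchy hypersurface of positive mean curvature and a later one of negative mean curvature. Hawking's theorem \cite{HE} bounds the length of timelike curves to the past of the first and to the future of the second. The region between them is compact, so all timelike curves have uniformly bounded length. The two hypersurfaces are barriers, and there is a maximal Cauchy hypersurface between them by \cite{Ger}. \qed

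\appendix

\section{Local existence theorem}\label{app-local}
We use the following standard facts on quasilinear wave equations; see \cite{HKM,Rin09}. On manifolds of bounded geometry they follow from the local theory and finite speed of propagation.

Let $k>\frac n2+1$, and suppose that $P(\Go)$ is bounded in every Sobolev norm. Consider Cauchy data with $\|G-\Go\|_k<\infty$, for which the slice is uniformly spacelike and $\p_t$ is uniformly timelike. Then $P(G)=0$ has a unique local solution. It can be continued as long as these three conditions hold uniformly, and it retains any higher Sobolev regularity of the data. On compact subintervals of its interval of existence it depends continuously, in $\|\cdot\|_k$, on the data and on $(\mu,\la)$. We refer to this last property as Cauchy stability.

The slices of these solutions are Cauchy hypersurfaces. Hence the vacuum pieces constructed in successive gauges all embed in the maximal globally hyperbolic development of the initial data.

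\section{Some identities}

\subsection{The constraints}\label{app-constraint}
For the data \eqref{data} we have $\tr K=(d+\chi)/\mu$ and $\mathrm{div}\,K=\n\chi/\mu$. So the momentum constraint holds. Using $\mu^2=N+n-1$, we find
\begin{align*}
|K|^2&=\mu^{-2}\Big(d+2\chi+\big(n+\tfrac{(n-1)^2}{N}\big)\chi^2\Big),\\
(\tr K)^2-|K|^2&=d+2\chi-\tfrac{n-1}{N}\chi^2 .
\end{align*}
The scalar curvature of $\tilde g$ is $R_0-N$. The Hamiltonian constraint is therefore
\[
R_0+n+2\chi-\tfrac{n-1}{N}\chi^2=0,
\]
and $\chi$ was defined as a root of this equation.

\subsection{The conformal change}\label{app-conf}
In spacetime dimension $\mu^2+2$, the conformal transformation law for $\breve g=e^{2t/\mu}G$ is
\[
\Ric(\breve g)=\Ric(G)-\mu\,\mathrm{Hess}_G\,t+dt^2-\mu^{-1}\big(\tr_G\mathrm{Hess}_G\,t+\mu G^{00}\big)G .
\]
Since $\Gamma[\n]^0_{\alpha\beta}=0$, we have $\tr_G\mathrm{Hess}_G\,t=-V^0$. By \eqref{def-Z}, the last bracket equals $-Z^0-\mu$. Also
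\[
\lie_ZG=\lie_VG-2\mu\,\mathrm{Hess}_G\,t-\mu\,\p_tG .
\]
Combining these formulas gives $2\Ric(\breve g)=P(G)+\lie_ZG+2\mu^{-1}Z^0G$, which is \eqref{conf}.

\subsection{The Lichnerowicz Laplacian of a round metric}\label{app-sphere}
Let $\ga$ have constant curvature $1/(n-1)$.

On functions, the eigenvalues of $\Delta_L$ are among the numbers $j(j+n-1)/(n-1)$, $j\ge0$. They are positive for $j\ge1$ and greater than $2$ for $j\ge2$. The eigenfunctions $\psi$ with $j=1$ satisfy $\lie_{\n\psi}\ga=-\frac2{n-1}\psi\ga$.

On $1$-forms, $\Delta_L=\n^*\n+1$. All its eigenvalues are greater than $1$, since there are no parallel $1$-forms.

On symmetric $2$-tensors, $\Delta_L(\psi\ga)=(\Delta_L\psi)\ga$. On trace-free ones, $\Delta_L=\n^*\n+\frac{2n}{n-1}>2$.

So the eigenvalues on the components $00$, $0i$ and $ij$ exceed $0$, $1$ and $2$ respectively, by a fixed amount $\beta>0$. The only exceptions are the homogeneous tensors and the tensors $\psi\ga$ with $j=1$.

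\end{document}
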